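# The computational gap in stochastically transitive models: a faster estimator by monotone rearrangement, and a low-degree barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n\times n$ strongly stochastically transitive matrix can be estimated from noisy comparisons with squared Frobenius error about $n$, but the best known polynomial-time rate is $n^{7/6}$. A statistical-computational gap has been conjectured. Using the contraction property of the monotone rearrangement, we give a polynomial-time estimator with rate $n^{17/16}$, up to logarithms. We then prove the conjectured gap in the low-degree model: polynomial estimators of degree $n^{c}$ have worst-case risk at least $n^{1+1/150}$.

## 1. The problem and the results

A matrix is *bi-isotonic* if it is nondecreasing along its rows and columns. Let $\mathbb B_n$ be the set of matrices in $[0,1]^{n\times n}$ that become bi-isotonic after permuting their rows and columns.

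A matrix of winning probabilities is *strongly stochastically transitive* (SST) if $M_{ij}+M_{ji}=1$ and the players can be ranked so that $M_{ik}\ge M_{i'k}$ for all $k$ whenever $i$ is above $i'$. SST matrices belong to $\mathbb B_n$.

An observation of entry $(i,j)$ is an independent Bernoulli$(M_{ij})$ variable. In the standard *Poisson model*, each entry is observed an independent Poisson number of times, with a fixed positive mean. The risk is $\mathbb E\|\hat M-M\|_F^2$.

### Previous results

Up to logarithms, the minimax risk is $n$ [SBGW, MPW]. It is attained by least squares, for which no efficient algorithm is known. The known polynomial-time rates, also up to logarithms, are:

| Authors | Rate |
|---|---|
| Shah, Balakrishnan, Guntuboyina, Wainwright [SBGW] | $n^{3/2}$ |
| Mao, Pananjady, Wainwright [MPW] | $n^{5/4}$ |
| Liu, Moitra [LM], with $n^{o(1)}$ samples per entry | $n^{7/6+o(1)}$ |
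| Pilliat, Carpentier, Verzelen [PCV2] | $n^{7/6}$ |

It is conjectured that efficient estimators cannot attain the rate $n$; see [MPW, LM, GCV] and the survey [CV]. There is no gap when one permutation is known [LM, PCV1], or when $M$ takes boundedly many values [GCV]. The planted-clique bound of [SBW] concerns adaptation, not worst-case risk. To my knowledge, no superlinear lower bound on the worst-case risk was known for low-degree polynomials or under a standard hardness assumption.

### New results

**Theorem 1.** In the Poisson model there are a constant $K$ and a randomized polynomial-time estimator such that, for all $n\ge2$,
$$\sup_{M\in\mathbb B_n}\mathbb E\|\hat M-M\|_F^2\le K\,n^{17/16}\log^K (2n) .$$

**Theorem 2.** For every $\gamma<1/146$ there is $c>0$ such that, for all large $n$, some prior on $n\times n$ SST matrices has the following property. Fix any design in which each pair is compared at most $n^c$ times. Every estimator whose entries are polynomials of degree at most $n^c$ in the outcomes has Bayes risk
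$$\mathbb E\|\hat M-M\|_F^2\ge n^{1+\gamma}.$$

Theorem 2 covers the original model with one comparison per pair. By conditioning on the design, it also covers the Poisson model and the larger class $\mathbb B_n$.

Theorem 2 is unconditional for polynomial estimators. For arbitrary polynomial-time algorithms it is evidence of the usual low-degree kind [SW], not a proof. I do not determine the exact computational exponent.

### Method

Anevski and Fougères [AF] estimate a monotone function by sorting a preliminary estimate. Sorting preserves order and commutes with adding constants, so it is a contraction in the supremum norm. We apply this to noisy weighted row sums. Sorting them estimates the score of the row of *each true rank*, without knowing which row that is. Two cuts then handle polynomially many weight vectors at once (Lemma 1).

The resulting algorithm stalls on small corners of blocks, when the variation of typical rows masks the covariance created by the corners. The prior in Theorem 2 makes this masking exact. The two proofs are logically independent.

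Trisection, envelopes and spectral weights appear in [LM, PCV1, PCV2]. Discarding points near a random threshold is the padded-decomposition idea of [LS]. The lower bound uses the cumulant method of [SW], conditioning as in [EGV], and moment matching in the spirit of [DKS].

## 2. Tools for the upper bound

In Sections 2 and 3, $\lesssim$ hides constants and fixed powers of $\log n$. Fix true orders of the rows and columns that make $M$ bi-isotonic. A partition is *ordered* if each group lies entirely below the next in the true order.

**Batches.** Split the data at random into $O(\log^2 n)$ independent Poisson batches. In a batch, keep the first observation of each entry, or $0$ if there is none, and divide by the probability of having one. This gives a matrix $Y$ with mean $M$ and independent entries of size $\lesssim1$.

Every concentration estimate below concerns a fresh batch and objects determined earlier. There are polynomially many such estimates. For a suitable $1\le\tau\lesssim1$, they all hold on a *good event* of probability at least $1-n^{-2}$. Put
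$$T_0=2\lfloor\log_2n\rfloor+1,\qquad W=64T_0\tau .$$

We use one published estimation result.

**Fact** ([PCV1]). Suppose $H\in[0,1]^{n\times n}$ is bi-isotonic up to a permutation of its rows only. Under Poisson sampling with mean $\nu\in[1/n,1]$ per entry, a polynomial-time estimator satisfies $\mathbb E\|\hat H-H\|_F^2\lesssim n/\nu$.

Padding with zeros extends this to smaller rectangular matrices.

Given an ordered partition of the columns, let $Q$ be the projection that averages within its groups. Moving each observation to a uniformly random column of the same group gives an exact Poisson sample from $MQ$. The column order of $MQ$ is known. Hence one batch yields $\hat H$ with
$$\mathbb E\|\hat H-MQ\|_F^2\lesssim n.\tag{1}$$
We may assume $\hat H=\hat HQ$.

### 2.1 The rearrangement cut

A *test* is a unit vector with nonnegative entries. A set of rows is *flat* for a family $\mathcal W$ of tests if $|\langle M_i-M_{i'},w\rangle|\le2W+2\tau$ for all its rows $i,i'$ and all $w\in\mathcal W$.

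**Lemma 1.** Given a set $S$ of rows and polynomially many tests $\mathcal W$, one fresh batch suffices to discard some rows and split the others into a lower, a middle and an upper part, in polynomial time, so that:

1. each row is discarded with conditional probability at most $8\tau/W$;
2. on the good event, the three parts are ordered, the outer parts each have at most $|S|/2$ rows, and the middle part is flat for $\mathcal W$.

*Proof.* Let $p=|S|$, and let $s_w(k)$ be the score $\langle M_i,w\rangle$ of the row of true rank $k$ in $S$. It is nondecreasing in $k$. On the good event, each observed score $\langle Y_i,w\rangle$ is within $\tau$ of its mean.

Let $\hat s_w$ be the increasing rearrangement of the observed scores. Rearrangement preserves order and commutes with adding constants. Hence, as in [AF, Theorem 1],
$$\max_k|\hat s_w(k)-s_w(k)|\le\tau.\tag{2}$$

Put $k_0=\lceil p/2\rceil$. Let $k_+$ be the least rank for which some $w\in\mathcal W$ has $\hat s_w(k_+)\ge\hat s_w(k_0)+W$. If there is none, set $k_+=p+1$ and make no upper cut. Otherwise, take such a $w$ and draw $t$ uniformly from $[\hat s_w(k_0),\hat s_w(k_0)+W]$. Discard rows whose observed score is within $2\tau$ of $t$. Rows with observed score above $t+2\tau$ form the upper part.

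By (2), upper rows have true score greater than $t+\tau\ge s_w(k_0)$, so their ranks exceed $k_0$. The other surviving rows have true score less than $t-\tau\le s_w(k_+)$. They therefore lie below all upper rows and have ranks less than $k_+$.

Define $k_-$ and the lower part symmetrically. Middle rows have ranks strictly between $k_-$ and $k_+$. They are flat by (2) and the choice of $k_\pm$. Each of the two thresholds discards a given row with probability at most $4\tau/W$. ∎

### 2.2 Spectral tests

Let $X\in\mathbb R^{p\times k}$, with $p,k\le n$, have rows $X_1\le\dots\le X_p$ coordinatewise. Let $\Pi$ be the projection that subtracts the mean row. Put $\Sigma=X^\top\Pi X$ and $V=\operatorname{tr}\Sigma$.

**Lemma 2.** The $m$-th largest eigenvalue satisfies $\lambda_m(\Sigma)\lesssim V/m^2$.

*Proof.* For $a\le p/2$, monotonicity gives
$$a\|X_{p+1-a}-X_a\|^2\le\sum_{i\le a}\|X_{p+1-i}-X_i\|^2\le2V.\tag{3}$$
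Divide the rows into $L\le1+\log_2p$ shells $\{i:a\le\min(i,p+1-i)<2a\}$, where $a$ is a power of two. A shell has at most $2a$ rows and squared diameter at most $2V/a$.

Squared distances are superadditive along a coordinatewise chain. Thus, for any integer $j\ge1$, a greedy scan divides a shell into at most $j$ pieces of squared diameter at most $2V/(aj)$. Replace each row by the first row of its piece. This gives a matrix of rank at most $jL$ with squared error at most $4VL/j$.

It follows that $\sum_{m>jL}\lambda_m\le4VL/j$, and so $\lambda_{2jL}\le4V/j^2$. For $m<2L$, use $\lambda_m\le V$. ∎

Suppose $Z^1,Z^2,Z^3$ are independent noisy copies of $X$. Their errors are independent, centered and sub-Gaussian with parameter $\lesssim1$. Let $\hat\Sigma$ be the symmetric part of $(Z^1)^\top\Pi Z^2$.

For such a noise matrix $E$ and a fixed $p\times k$ matrix $A$, the usual net bounds give $\|E\|\lesssim\sqrt p+\sqrt k$ and $\|A^\top E\|\lesssim\|A\|\sqrt k$. Expanding $\hat\Sigma$, we obtain on the good event
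$$\|\hat\Sigma-\Sigma\|\lesssim\eta:=\sqrt{k(p+V)}+k.$$

Let $P_m$ project onto the top $m$ eigenvectors of $\hat\Sigma$. The *spectral tests* are the normalized nonzero vectors $(P_m(Z^3_i-Z^3_{i'}))_+$, over all $m,i,i'$.

**Lemma 3.** Suppose a subset of the rows of $X$ is flat for the spectral tests. Let $u\ge0$ be its $a$-th highest row minus its $a$-th lowest row. On the good event,
$$\|u\|^2\lesssim1+(V/a)^{1/5}+\eta/a.$$

*Proof.* Assume $u\ne0$. For $l\le a$, let $u_l\ge u$ be the $l$-th highest row minus the $l$-th lowest. Let $\bar u$ be their average and $s=\|\bar u\|^2\ge\|u\|^2$. The pairs are disjoint, so
$$a\,\bar u\bar u^\top\preceq\sum_lu_lu_l^\top\preceq2\Sigma.$$

If $\|\hat\Sigma-\Sigma\|>as/32$, we are done. Otherwise, let $m$ count the eigenvalues of $\hat\Sigma$ above $as/16$, and put $v=(I-P_m)\bar u$. Then
$$a\|v\|^4\le2v^\top\Sigma v\le\tfrac3{16}as\|v\|^2 .$$
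Hence $\|P_m\bar u\|^2\ge s/2$, and some $l$ has $y:=\|P_mu_l\|\ge\sqrt{s/2}$. Weyl's inequality gives $\lambda_m(\Sigma)\ge as/32$. By Lemma 2, $m\lesssim\sqrt{V/(as)}$.

Let $g=P_m(Z^3_i-Z^3_{i'})$ for the pair defining $u_l$. On the good event,
$$\langle u_l,g\rangle\ge y^2-\tau y,\qquad\|g\|\le y+\tau\sqrt m.$$
If $y<2\tau$, then $s\lesssim1$. Otherwise, since $u_l\ge0$, flatness gives
$$1\gtrsim\frac{\langle u_l,g_+\rangle}{\|g_+\|}\ge\frac{y^2}{2(y+\tau\sqrt m)}.$$
Thus $s\lesssim1+\sqrt m\lesssim1+(V/(as))^{1/4}$, which proves the claim. ∎

### 2.3 A corner inequality

Write $\operatorname{Var}(B)=\min_t\sum_{ij}(B_{ij}-t)^2$.

Let $B$ be a bi-isotonic $p\times p'$ matrix. Below, $a\le p$ and $b\le p'$ range over powers of two. Let $\alpha_a$ be the $\ell_1$ distance between the $\lceil a/4\rceil$-th highest and the $\lceil a/4\rceil$-th lowest rows. Define $\beta_b$ likewise for columns.

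**Lemma 4.** There are numbers $\kappa^\pm_{ab}\ge0$ such that
$$\operatorname{Var}(B)\lesssim\sum_a\frac{a\alpha_a^2}{p'}+\sum_b\frac{b\beta_b^2}{p}+\sum_{\pm,a,b}ab(\kappa_{ab}^\pm)^2 .$$
Each $\kappa=\kappa^\pm_{ab}$ satisfies:

1. $b\kappa\le2\alpha_a$ and $a\kappa\le2\beta_b$;
2. $\kappa$ is at most the oscillation of a column whose index depends only on $(\pm,b,p')$, and at most that of a row whose index depends only on $(\pm,a,p)$.

*Proof.* Put
$$i^0=\lceil p/2\rceil,\quad i^1=\lceil p/4\rceil,\quad i_a=p+1-a,\quad i'_a=p+1-\lceil a/2\rceil,$$
and define $j^0,j^1,j_b,j_b'$ likewise. Let $f=(B-B_{i^0j^0})_+$. It is bi-isotonic, vanishes on $[1,i^0]\times[1,j^0]$, and has increments no larger than those of $B$. Dyadic summation gives
$$\|f\|_F^2\le\sum_{a,b}ab\,f(i_a,j_b)^2.\tag{4}$$
Set
$$\kappa^+_{ab}=\Big(f(i_a,j_b)-\max\{f(i^1,j'_b),\,f(i'_a,j^1)\}\Big)_+ .$$

If this is positive, then $f(i_a,j)-f(i^1,j)\ge\kappa^+_{ab}$ for every $j\in[j_b,j'_b]$. There are at least $b/2$ such columns, including $j_b$. Both rows lie between those defining $\alpha_a$. This argument and its transpose prove properties 1 and 2.

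If $f(i^1,j'_b)>0$, then $f(i,j'_b)-f(i,j^0)\ge f(i^1,j'_b)$ for every $i\in[i^1,i^0]$. There are at least $p/4$ such rows, so $f(i^1,j'_b)\le4\beta_b/p$. With the transposed bound, we get
$$f(i_a,j_b)\le\kappa^+_{ab}+4\beta_b/p+4\alpha_a/p'.$$
Insert this into (4). Treat $(B_{i^0j^0}-B)_+$ in the same way after reversing both orders. ∎

## 3. Proof of Theorem 1

### 3.1 The algorithm

A *run* maintains ordered partitions of the surviving rows and columns. It starts from the trivial partitions and performs $T_0$ phases. Within a phase, $M$ is restricted to the indices surviving at its start, and $Q$ refers to the column partition at its start.

A group has *class* $r$, a power of two, if its size is in $[r,2r)$. A phase has three steps.

**Step 1: label the blocks.** For each pair of classes $(r,c)$, list the row groups $R_1<R_2<\cdots$ and column groups $C_1<C_2<\cdots$ of these classes. Let $\mu_{kl}$ be the mean of $M$ on $R_k\times C_l$. Put
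$$v_{kl}=\mu_{k+1,l+1}-\mu_{k-1,l-1},$$
where a missing upper term is $1$ and a missing lower term is $0$. Then $v_{kl}$ bounds the oscillation of $M$ on $R_k\times C_l$. With $g=\min(r,c)$, telescoping along diagonals gives $\sum v_{kl}\le4n/g$.

Empirical block means give $|\hat v_{kl}-v_{kl}|\le\tau/g$. Label a block *low* if $\hat v_{kl}\le2\tau/g$. Otherwise, label it by the integer power of two $h$ with $h/2<\hat v_{kl}\le h$. There are $O(\log n)$ labels. On the good event:

- low blocks have oscillation at most $3\tau/g$;
- blocks labelled $h$ have oscillation at most $2h$, their number is at most $16n/(gh)$, and $gh\ge1$.

**Step 2: first cut.** Compute $\hat H$ as in (1). Apply Lemma 1 to each row group $R$, using as tests the normalized nonzero vectors $(\hat H_i-\hat H_{i'})_+$ for $i,i'\in R$. Call the middle part $\tilde R$.

**Step 3: second cut.** For each class $c$ and label $h$, let $\mathcal A(R,c,h)$ be the set of class-$c$ groups $C$ for which $R\times C$ has label $h$. Apply Lemma 1 to $\tilde R$ with all of the following tests:

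- (a) the normalized all-ones vector;
- (b) the normalized indicator of each column group;
- (c) the normalized indicator of the union of each $\mathcal A(R,c,h)$;
- (d) for each $\mathcal A(R,c,h)$, the spectral tests of the matrix
$$X_{iC}=\langle M_i,\mathbf 1_C\rangle/\sqrt{|C|},\qquad i\in\tilde R,\ C\in\mathcal A(R,c,h).$$

In (d), three fresh batches supply the noisy copies, and coordinate $C$ is identified with the unit vector $\mathbf 1_C/\sqrt{|C|}$. Call the new middle part $R'$.

Steps 2 and 3 are also applied to the columns, against the row partition at the start of the phase. Each group is then replaced by its at most five parts.

Call $R$ *stuck* if $|R'|>|R|/2$, and likewise for columns. Every part of $R$ other than $R'$ has size at most $|R|/2$.

### 3.2 Stuck blocks have small variance

Let $\Lambda$ be $1$ plus $1/n$ times the total squared error of the two uses of (1) in the phase. Given ordered starting partitions, $\mathbb E\Lambda\lesssim1$.

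**Proposition 5.** On the good event,
$$\sum_{R,C\text{ stuck}}\operatorname{Var}(M_{R'\times C'})\lesssim\Lambda n^{17/16}.$$

*Proof.* Let $e_i=\|\hat H_i-(MQ)_i\|$. For $i$ above $i'$ in $\tilde R$, the vector $u=(MQ)_i-(MQ)_{i'}$ is nonnegative. It is therefore within $e_i+e_{i'}$ of $(\hat H_i-\hat H_{i'})_+$. The tests of Step 2 are constant on column groups, so flatness gives $\|u\|^2\lesssim1+e_i^2+e_{i'}^2$.

Let $V_R$ be the sum of squared deviations of the rows $(MQ)_i$, $i\in\tilde R$, from their mean. Summing over pairs gives
$$\sum_RV_R\lesssim n\Lambda.\tag{5}$$

Apply Lemma 4 to each stuck block $R'\times C'$. If $u$ is the difference of the two rows defining $\alpha_a$, then $\alpha_a\le\langle u,\mathbf 1_C\rangle$. Also $|C'|>|C|/2$. By (3), $\sum_Ca\alpha_a^2/|C'|\lesssim V_R$. Thus, by (5) and its transpose, the first two sums in Lemma 4 contribute $\lesssim n\Lambda$.

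For the corner terms, fix the classes $r,c$, the numbers $a,b$, the sign and the label. There are $\lesssim1$ such choices. Sums below run over the corresponding stuck blocks. Put
$$x=\frac ar\le2,\qquad y=\frac bc\le2,\qquad E=\frac{ab}n\sum\kappa^2.$$
We must show that $E\lesssim\Lambda n^{1/16}$.

The oscillations of one column over ordered row groups sum to at most $1$. Lemma 4(2) and its transpose therefore give $\sum\kappa\le n/\max(r,c)$. For low blocks, $\kappa\lesssim1/g$, so $E\lesssim1$. For label $h$, put $\theta=(gh)^{-1/2}\le1$. Since $\kappa\le2h$,
$$E\lesssim xy/\theta^2.\tag{6}$$
Write $k_R=|\mathcal A(R,c,h)|$ and $N=\sum_Rk_R\lesssim n\theta^2$. We derive three more bounds.

*All-ones test.* Test (a) gives $\sum_Cb\kappa\lesssim\sqrt n$ for each $R$. There are at most $n/r$ row groups, so
$$E\lesssim xh\sqrt n.\tag{7}$$

*Indicator tests.* Suppose $c\le r$. The column version of (b) gives $a\kappa\lesssim\sqrt r$. Test (c) gives $\sum_Cb\kappa\lesssim\sqrt{ck_R}$. By Cauchy–Schwarz, $nE\lesssim\sqrt{cNn}$. Since $c=g$, this yields
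$$E\lesssim h^{-1/2}.\tag{8}$$
If $r<c$, transpose the argument.

*Spectral tests.* Both (7) and its transpose hold, so we may assume $x\le y$. Lemma 3 and Lemma 4(1) give, for each $R$,
$$\sum_C\frac{(b\kappa)^2}{c}\lesssim1+\Big(\frac{V_R}a\Big)^{1/5}+\frac{\sqrt{k_R(r+V_R)}+k_R}{a}.$$
Multiply by $r/n$ and sum over $R$. By (5), Jensen's inequality and Cauchy–Schwarz,
$$\frac yxE\lesssim\Lambda\Big(x^{-1/5}+\frac\theta x\Big).$$

If $y\le\theta$, then (6) already gives $E\lesssim1$. Otherwise the last display gives $E\lesssim\Lambda x^{-1/5}$. Combining this with (7) and (8),
$$E^8=E\cdot E^2\cdot E^5\lesssim(xh\sqrt n)\cdot h^{-1}\cdot\Lambda^5x^{-1}=\Lambda^5\sqrt n .\qquad∎$$

### 3.3 Completing the proof

Consider an entry $(i,j)$ that survives a run. Its row group can halve at most $\lfloor\log_2n\rfloor$ times, and so can its column group. In some phase neither halves. Hence each final block lies inside a stuck block $R'\times C'$ of some phase.

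The variances of disjoint sub-blocks sum to at most the variance of the block containing them. By Proposition 5, the total variance of the final blocks, restricted to the good event, has expectation $\lesssim n^{17/16}$.

For the final column partition, $\|M-MQ\|_F^2$ is at most this total variance. One more use of (1) therefore estimates the surviving submatrix with expected squared error $\lesssim n^{17/16}$.

By Lemma 1(1), a given entry fails to survive with probability at most $32T_0\tau/W=1/2$. Perform $\lceil2\log_2n\rceil$ independent runs. Estimate each entry from the first run in which it survives, or by $1/2$ if there is none, and clip to $[0,1]$.

Entries that never survive, and the complement of the good event, contribute $O(1)$ to the risk. Each phase uses $O(1)$ batches, so $O(\log^2n)$ batches suffice. All steps take polynomial time. ∎

## 4. Proof of Theorem 2

Notation is reset in this section. The letter $A$ denotes absolute constants, and $\asymp$ hides only constants.

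Choose $b\in(1/2,3/5)$ with $(b-\frac12)/(14+b)>\gamma$. This is possible because $\gamma<1/146$. Put
$$q=\lfloor n^{1/(14+b)}\rfloor,\quad\rho=q^{-1/2},\quad x=q^{-6},\quad h=\frac1{20q},\quad\lambda=\frac{nx^2}{q^2}\asymp q^b .$$

### 4.1 The prior

Split the players into two halves, called rows and columns. Split each half into $q$ fixed groups of size at most $n/q$. A pair $(r,s)$ consisting of a row group and a column group is a *cell*. Give the cells independent marks $\varepsilon_{rs}\sim\mathrm{Bernoulli}(\rho)$.

Independently, give each player $i$ a type $u_i\in\{\pm1,\dots,\pm T\}$, where $T=8q+2$. The types $T$ and $-T$ each have probability $x$. Every other type has probability $p=(\frac12-x)/(8q+1)$.

We define the following functions on positive types and extend them to be odd. Inner products refer to the distribution of a type.

- For $k\le2q$, let $I_k=\{4k-3,\dots,4k\}$. The function $\varphi_k$ takes the values $(1,-1,-1,1)$ on $I_k$ and vanishes elsewhere. Put $\bar\varphi=q^{-1}\sum_{s\le q}\varphi_{2s}$ and $I_{2q+1}=\emptyset$.
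- Let $o=\mathbf 1_{\{T\}}$ and $\chi=(x/p)\mathbf 1_{\{T-1\}}$.
- For $s\le q$, define $d_s$ from $d_s(0)=0$ by its increments. For $u\le8q$,
$$d_s(u)-d_s(u-1)=2/q+2\cdot\mathbf 1\{u\in I_{2s-1}\cup I_{2s}\cup I_{2s+1}\}.$$
The increments at $T-1$ and $T$ are $4$ and $0$, respectively.

Define $\delta>0$ by
$$8p\delta^2/q=x^2h^2\|o-\chi\|^2.\tag{9}$$
Since $\|o-\chi\|^2=2x+2x^2/p\asymp x$, we have $\delta\asymp qx^{3/2}h=x^{5/4}\rho h$. Set
$$a_s^0=\delta(d_s+\varphi_{2s-1}),\qquad a_s^1=\delta(d_s+\varphi_{2s}-\bar\varphi)-xh\chi .$$
The increments of $d_s$ dominate the negative increments of the other terms; here we use $x^2h/p\le\delta$ for large $q$. So both functions are nondecreasing. Their absolute values are at most $\delta d_s(T)\le44\delta$.

Let $\omega(u,v)$ equal $1$ if $u=v=T$, equal $-1$ if $u=v=-T$, and vanish otherwise. It is nondecreasing in each argument. For $(i,j)$ in cell $(r,s)$, put
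$$O_{ij}=h\varepsilon_{rs}\,\omega(u_i,u_j),\qquad L_{ij}=a_s^{\varepsilon_{rs}}(u_i)+a_r^{\varepsilon_{rs}}(u_j),$$
$$X_{ij}=O_{ij}+L_{ij},\qquad S_{ij}=4h(r+s)+X_{ij}.$$
Then
$$|L_{ij}|\le Ax^{5/4}\rho h.\tag{10}$$

For large $q$ we have $|X_{ij}|\le2h$. Hence $0\le S_{ij}\le1/2$, and $S$ is bi-isotonic when both halves are sorted first by group and then by type.

Let row player $i$ beat column player $j$ with probability $M_{ij}=(1+S_{ij})/2$. Games within a half are fair. The resulting matrix is SST: rank all row players above all column players, with larger rows of $S$ stronger and larger columns weaker.

### 4.2 Small cumulants do not depend on the marks

**Lemma 6.** Conditionally on $\varepsilon$, every joint cumulant of odd order of entries of $X$ vanishes. The conditional covariance of two distinct entries does not depend on $\varepsilon$.

*Proof.* Negating all types preserves their law and negates $X$. This proves the first claim.

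Entries with no common player are conditionally independent. By symmetry, it remains to treat two entries in the same row $i$. For $(i,j)$ in cell $(r,s)$,
$$\mathbb E[X_{ij}\mid\varepsilon,u_i]=(\delta d_s+g_s^{\varepsilon_{rs}})(u_i),$$
where
$$g_s^0=\delta\varphi_{2s-1},\qquad g_s^1=\delta(\varphi_{2s}-\bar\varphi)+xh(o-\chi).$$

The $\varphi_k$ are orthogonal, with squared norm $8p$, and they are orthogonal to $o-\chi$. Each $d_s$ is affine on each $I_k$, so $d_s\perp\varphi_k$. Also $d_s\perp o-\chi$, because $d_s(T)=d_s(T-1)$. By (9),
$$\langle g_s^1,g_{s'}^1\rangle=8p\delta^2(\mathbf 1_{s=s'}-1/q)+x^2h^2\|o-\chi\|^2=8p\delta^2\mathbf 1_{s=s'}.$$
The same value holds for $\langle g_s^0,g_{s'}^0\rangle$, while $\langle g_s^0,g_{s'}^1\rangle=0$.

Thus, for distinct columns in groups $s$ and $s'$, the conditional covariance is
$$\delta^2\langle d_s,d_{s'}\rangle+8p\delta^2\mathbf 1_{s=s'},$$
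whatever the marks are. ∎

### 4.3 Reduction to cumulants

Games within a half are independent of everything else, so we may condition on them. The other games are the edges $e$ of a bipartite multigraph. Their outcomes $Y_e\in\{\pm1\}$ have conditional means $S_e$.

Fix a row–column pair $e_0$, regarded as an additional edge, and put $z=O_{e_0}$. Then $\mathbb Ez^2=2\rho x^2h^2$.

Let $D=\lfloor n^c\rfloor$ and $m=D+1$. For a set $\alpha$ of observed edges, let $\kappa_\alpha$ be the joint cumulant of $z$ and $(S_e)_{e\in\alpha}$. Replacing $S_e$ by $X_e$ does not change it. The next lemma is a version of the bound in [SW].

**Lemma 7.** Every polynomial $f(Y)$ of degree at most $D$ satisfies
$$\mathbb E(f-z)^2\ge\mathbb Ez^2-\Gamma,\qquad\Gamma:=\sum_{|\alpha|\le D}2^{|\alpha|}\kappa_\alpha^2.$$

*Proof.* Given $S$, generate the outcomes independently as follows. With probability $1/2$, let $Y_e$ be a fair sign and put $U_e=2Y_e$. Otherwise, let $Y_e$ have mean $2S_e$ and put $U_e=0$. Conditionally on $S$,
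$$\mathbb EU_e=0,\qquad\mathbb EU_e^2=2,\qquad\mathbb EU_eY_e=1.$$

Write $U^\beta=\prod_{e\in\beta}U_e$, and let $G=\sum_{|\beta|\le D}\kappa_\beta U^\beta$. Then $\mathbb EG^2=\Gamma$. For $|\alpha|\le D$, the moment–cumulant formula gives
$$\mathbb E[GY^\alpha]=\sum_{\beta\subseteq\alpha}\kappa_\beta\,\mathbb ES^{\alpha\setminus\beta}=\mathbb E[zS^\alpha]=\mathbb E[zY^\alpha].$$
We may take $f$ multilinear, so $\mathbb E[fz]=\mathbb E[fG]$. Therefore $\mathbb E(f-z)^2=\mathbb E(f-G)^2+\mathbb Ez^2-\Gamma$. ∎

### 4.4 Bounding the cumulants

We use two standard facts. A joint cumulant vanishes if its arguments split into two nonempty independent families. Also, its expression in terms of moments gives
$$|\kappa(Z_1,\dots,Z_k)|\le k^k\max_\pi\prod_{P\in\pi}\mathbb E\prod_{i\in P}|Z_i|,\tag{11}$$
where $\pi$ ranges over partitions of $\{1,\dots,k\}$.

For $B\subseteq\alpha\cup\{e_0\}$, let $K_B(\varepsilon)$ be the joint cumulant, conditional on $\varepsilon$, of the variables indexed by $B$. These are $z$ at $e_0$ and $X_e$ elsewhere. Note that $K_B$ depends only on the marks of the cells met by $B$. The law of total cumulance [Br] states that
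$$\kappa_\alpha=\sum_{\{B_0,\dots,B_k\}}\kappa(K_{B_0},\dots,K_{B_k}),\tag{12}$$
where the sum is over partitions of $\alpha\cup\{e_0\}$, with $e_0\in B_0$.

Call a partition *admissible* if:

1. every piece $B_l$ is connected;
2. every piece other than $B_0$ has at least four edges or consists of two parallel edges;
3. the pieces can be listed, starting with $B_0$, so that each later piece shares a cell with an earlier one.

Only admissible partitions contribute to (12). Condition 1 follows from independence of the types, and condition 3 from independence of the marks. If condition 2 fails, Lemma 6 makes one argument of the outer cumulant constant. That cumulant has at least two arguments, so it vanishes.

Let $v(B)$ be the number of players met by $B$, and let $\varepsilon_e$ be the mark of the cell containing $e$. We claim that each piece of an admissible partition satisfies
$$|K_B|\le(Amh)^{|B|}\,x^{v(B)}\prod_{e\in B}(\varepsilon_e+\rho).\tag{13}$$

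To prove this, expand $X=O+L$ multilinearly. Consider the term in which $F\subseteq B$ is the set of edges carrying $O$. A product of $O$'s vanishes unless all its players have type $\pm T$. By (10) and (11), the term is at most
$$(Amh)^{|B|}\;x^{\,v(F)+\frac54|B\setminus F|}\;\rho^{|B\setminus F|}\prod_{e\in F}\varepsilon_e .$$
If $F\ne\emptyset$, connectedness gives $v(B)\le v(F)+|B\setminus F|$. If $F=\emptyset$, then $B\ne B_0$, and conditions 1 and 2 give $v(B)\le\frac54|B|$. Summing over $F$ proves (13).

For an edge set $F$ meeting $t(F)$ cells, independence of the marks gives
$$\mathbb E\prod_{e\in F}(\varepsilon_e+\rho)\le3^{|F|}\rho^{t(F)}.$$
Now apply (11) to the outer cumulant in (12). If $|\alpha|=d$, each term is at most $(Am^2)^{d+1}w$ in absolute value, where
$$w=h^{d+1}\,\rho^{\,t(\alpha\cup\{e_0\})}\prod_lx^{v(B_l)}.$$
There are at most $m^{d+1}$ partitions. By Cauchy–Schwarz,
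$$\Gamma\le\sum_{d\le D}(Am^5)^{d+1}\,\Omega_d,\tag{14}$$
where $\Omega_d$ is the sum of $w^2$ over all $\alpha$ of size $d$ and their admissible partitions.

### 4.5 Counting

Build each admissible configuration edge by edge, starting from $e_0$. List the pieces as in condition 3, and keep the current piece connected. The edge $e_0$ contributes $(x^2h\rho)^2$ to $w^2$.

Each pair of players has at most $m$ observed edges. The table bounds the number of choices for a further edge and the factor it contributes to $w^2$. A player is "new" if it is new to the current piece. A cell is "new" if no earlier edge lies in it.

| Edge | Choices | Factor | Product at most |
|---|---|---|---|
| First edge of a later piece, in an old cell | $m^2(n/q)^2$ | $x^4h^2$ | $m^2\lambda^2$ |
| One new player, new cell | $2m^2n$ | $x^2h^2\rho^2$ | $2m^2\lambda/q$ |
| One new player, old cell | $2m^3n/q$ | $x^2h^2$ | $2m^3\lambda/q$ |
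| No new player | $m^3$ | at most $h^2$ | $m^3\lambda/q$ |

So an edge that continues a piece contributes at most $5m^3\lambda/q$ in total. Put
$$\xi=(\lambda^5/q^3)^{1/4}\asymp q^{-(3-5b)/4}.$$
Since $b<3/5$, this is polynomially small in $n$. Also $\lambda/q\le\xi$.

A later piece with $j\ge4$ edges contributes at most
$$(5m^3)^j\lambda^2(\lambda/q)^{j-1}=(5m^3)^j\xi^4(\lambda/q)^{j-4}\le(5m^3\xi)^j.$$
A piece consisting of two parallel edges contributes at most $m^2\lambda^2\cdot mh^2\le(5m^3\xi)^2$. Each edge of $B_0$ after $e_0$ contributes at most $5m^3\xi$. There are at most $2^d$ sequences of piece sizes. Hence
$$\Omega_d\le(x^2h\rho)^2(10m^3\xi)^d.$$

By (14),
$$\Gamma\le Am^5(x^2h\rho)^2\sum_{d\le D}(Am^8\xi)^d.$$
Choose $c>0$ so small that $m^8\xi\to0$ and $m^5x^2\to0$. Then $\Gamma\le\rho x^2h^2$ for large $n$. By Lemma 7, every polynomial $f$ of degree at most $D$ satisfies
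$$\mathbb E(f-z)^2\ge\rho x^2h^2.$$

Finally, take $e_0=(i,j)$ in cell $(r,s)$ and $f=2\hat M_{ij}-1-4h(r+s)$. Then
$$f-z=2(\hat M_{ij}-M_{ij})+L_{ij}.$$
By (10), $|L_{ij}|=o(\sqrt\rho\,xh)$. Hence $\mathbb E(\hat M_{ij}-M_{ij})^2\ge\rho x^2h^2/16$ for large $n$. Summing over the $\lfloor n^2/4\rfloor$ row–column pairs gives a risk of at least a constant times
$$n^2\rho x^2h^2\asymp n\lambda\rho\asymp n^{1+(b-1/2)/(14+b)}.$$
This exceeds $n^{1+\gamma}$ for large $n$. ∎
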